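\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title{Algebraic cycles for modular forms with Gaussian multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hodge and Tate classes relating a newform with complex multiplication by $\Q(i)$ to powers of the elliptic curve $y^2=t^3-t$ are classes of algebraic cycles, in every weight and at every level. The cycles are obtained by fibering a space of coprime polynomials in two ways and carrying the outcome to Kuga-Sato varieties with Thomae's formulas. It follows that the motive of such a newform is isomorphic to the motive of its Hecke character in Grothendieck's category.
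\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be the elliptic curve $y^2=t^3-t$. It has complex multiplication by the ring $\OO=\Z[i]$ of integers of $K=\Q(i)$, and we write $\nu=dt/y$. For $p,N\geq1$ and $u\in\OO$, the series
\[
 \theta^{(p)}_{u,N}(\tau)=\sum_{x\in u+N\OO}x^p\,q^{|x|^2},\qquad q=e^{2\pi i\tau},
\]
is a cusp form of weight $p+1$, and every newform with complex multiplication by $K$ is a linear combination of such series. A cusp form $F$ of weight $p+1$ defines a holomorphic $p$-form
\[
 \omega_F=F(\tau)\,d\tau\wedge dz_1\wedge\cdots\wedge dz_{p-1}
\]
on a Kuga-Sato variety $W$ of dimension $p$. If $F$ is a newform with complex multiplication by $K$, its Galois representation is induced from a Hecke character and, over a finite extension, occurs in the cohomology of $A^p$. The Tate conjecture therefore predicts cycles of codimension $p$ on $W\times A^p$.

The same prediction can be made for every imaginary quadratic field, and the construction of Chow-Heegner points in \cite{BDP} is contingent on it. For $p=1$ it is a theorem of Shimura \cite{Shimura}. For $p\geq2$ the cycles have, to our knowledge, been found only in isolated examples of small weight and level, such as modular K3 surfaces \cite{ShiodaInose} and a threefold studied in \cite{Schoen}. The recent proof of the Hodge conjecture for CM abelian varieties \cite{OpenAI} does not apply, because the difficulty is precisely to connect $W$ to an abelian variety. A comparison of periods, or an identification by absolute Hodge or motivated cycles, would not provide such a cycle either.

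In the following sections we prove the prediction for $K=\Q(i)$ in all weights and levels. Other fields are not treated. In Section \ref{sec:forms} we introduce a class of holomorphic forms that come from powers of $A$, together with certain theta forms on families of abelian varieties. In Section \ref{sec:fibrations} we show that the holomorphic forms on a cyclic cover of a space of polynomials belong to this class. The double fibration used there is the one by which Anderson evaluated Selberg character sums \cite{Anderson}; see \cite{DenefLoeser} for a geometric treatment of those sums. In Section \ref{sec:surfaces} we transfer the result to hyperelliptic curves and then to abelian surfaces, and in Section \ref{sec:cycles} we restrict to products of modular curves. For every $F=\theta^{(p)}_{u,N}$ the outcome is an identity
\[
 \omega_F\times\bar\nu\times\cdots\times\bar\nu=\sum_j c_j\,[Z_j]\qquad\text{in }H^{2p}(W\times A^p,\C),
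\]
where the $c_j$ are complex numbers and the $Z_j$ are subvarieties of codimension $p$.

\section{Forms of type $A$ and theta forms}\label{sec:forms}

Until Theorem \ref{thm:motives} all varieties are complex. We call a cohomology class algebraic if it is a $\C$-linear combination of classes of subvarieties.

\subsection*{Forms of type $A$}
For a smooth variety $X$, let $\Omega^p[X]$ be the space of $p$-forms that extend holomorphically to a smooth projective compactification $\overline X$. This space does not depend on $\overline X$ and injects into $H^p(X,\C)$. It is preserved by pullback and by the trace along finite \'etale maps. We say that $\alpha\in\Omega^p[X]$ is \emph{of type $A$} if
\[
 \alpha\times\bar\nu^{\times p}\in H^{2p}(\overline X\times A^p,\C)
\]
is algebraic. We need three properties of this notion.

\begin{itemize}
\item[(A1)] \emph{Linear combinations, products and pullbacks of forms of type $A$ are of type $A$. A form in $\Omega^p[X]$ is of type $A$ if its pullback under some dominant morphism $Y\to X$ is.}

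The first sentence is the functoriality of cycle classes. For the second, restrict to a subvariety of $Y$ that is finite \'etale over a dense open subset of $X$ and take the trace.

\item[(A2)] \emph{If $\alpha$ is the image of a class $\gamma\in H^{p+l,l}(A^j)$ under an algebraic correspondence, then $\alpha$ is of type $A$.}

On a power of $A$, the space $H^{1,1}$ is spanned by divisors and $H^{k,k}$ by products of $(1,1)$-classes. Hence $\gamma\times\bar\nu^{\times p}$ is algebraic.

\item[(A3)] \emph{Suppose that $\sum_j\alpha_j\times\beta_j$ is of type $A$, where $\alpha_j\in\Omega^p[X]$ and the $\beta_j\in\Omega^{p'}[Y]$ are linearly independent and of type $A$. Then every $\alpha_j$ is of type $A$.}

By complex conjugation, $\bar\beta_k\times\nu^{\times p'}$ is algebraic. Multiply $\sum_j\alpha_j\times\beta_j\times\bar\nu^{\times(p+p')}$ by this class and by $\eta^{\dim Y-p'}$, with $\eta$ ample on $\overline Y$, and integrate over $\overline Y\times A^{p'}$. This shows that $\sum_j(\int\beta_j\bar\beta_k\eta^{\dim Y-p'})\,\alpha_j$ is of type $A$ for all $k$. The matrix of these integrals is invertible by the Hodge-Riemann relations.
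\end{itemize}

\subsection*{Theta forms}
For $Z$ in the Siegel upper half-space $\mathbb H_g$, $\xi\in\C^g$ and a characteristic $m=(m_1,m_2)\in(\frac12\Z^g)^2$, put
\[
 \theta[m](Z,\xi)=\sum_{n\in\Z^g+m_1}\exp\bigl(\pi i\,n^{\mathsf T}Zn+2\pi i\,n^{\mathsf T}(\xi+m_2)\bigr).
\]
For two characteristics $m,m'$ we can write
\begin{equation}\label{eq:product}
 \theta[m](Z,\xi)\,\theta[m'](Z,i\xi)=\sum_{x}\varphi(x)\exp\bigl(\pi i\,\bar x^{\mathsf T}Zx+2\pi i\,x^{\mathsf T}\xi\bigr),
\end{equation}
where $x$ runs over $\OO^g+m_1+im_1'$ and $\varphi(x)=\exp2\pi i(m_2^{\mathsf T}\operatorname{Re}x+m_2'^{\,\mathsf T}\operatorname{Im}x)$. For $r\geq0$ we define a form of degree $g+r$ on $\mathbb H_g\times(\C^g)^r$, with coordinates $(Z,w_1,\dots,w_r)$, by
\begin{equation}\label{eq:Omega}
 \Omega^{g,r}_{m,m'}=\sum_x\varphi(x)\,e^{\pi i\bar x^{\mathsf T}Zx}\,(dZ\,x)_1\wedge\cdots\wedge(dZ\,x)_g\wedge x^{\mathsf T}dw_1\wedge\cdots\wedge x^{\mathsf T}dw_r .
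\end{equation}
Forms built from theta series in this way are classical; see for instance \cite{Weissauer}. We also need
\[
 s_{m,m'}=\sum_x\varphi(x)\,e^{\pi i\bar x^{\mathsf T}Zx}\,(x^{\mathsf T}v)\otimes(v_1\wedge\cdots\wedge v_g),
\]
where $v=(v_1,\dots,v_g)$ is the normalized basis of holomorphic differentials on $\C^g/(\Z^g+Z\Z^g)$.

The form \eqref{eq:Omega} is unchanged by $w_l\mapsto w_l+Zc+c'$ for all constant $c,c'\in\C^g$, because $x^{\mathsf T}dZ\,c$ is a combination of the $(dZ\,x)_j$. Now let $\gamma\in\mathrm{Sp}_{2g}(\Z)$ have automorphy factor $J=CZ+D$, so that it acts by $(Z,w)\mapsto(\gamma Z,J^{-\mathsf T}w)$ and $v\mapsto J^{-\mathsf T}v$. We have $d(\gamma Z)=J^{-\mathsf T}dZ\,J^{-1}$, and $x^{\mathsf T}d(J^{-\mathsf T})w$ is a combination of the entries of $dZ\,J^{-1}x$. So if $P(x)$ denotes the wedge product in \eqref{eq:Omega}, then $\gamma^*P(x)=\det(J)^{-1}P(J^{-1}x)$. The polynomial in $s_{m,m'}$ obeys the same rule.

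When the theta transformation formula \cite[Ch.~V]{Igusa} is applied to \eqref{eq:product}, the exponential factors belonging to $\xi$ and $i\xi$ cancel. Only $\det J$ and a root of unity $\kappa$ remain. Comparing Taylor coefficients in $\xi$ gives
\begin{equation}\label{eq:transformation}
 \gamma^*\Omega^{g,r}_{m,m'}=\kappa\,\Omega^{g,r}_{\tilde m,\tilde m'},\qquad
 \gamma^*s_{m,m'}=\kappa\,s_{\tilde m,\tilde m'},
\end{equation}
with the same $\kappa$ in both formulas, where $\tilde m,\tilde m'$ are the transformed characteristics. The principal congruence subgroup of level $8$ acts trivially. Hence \eqref{eq:Omega} descends to the $r$-th fiber power $\mathcal A_g^r$ of the universal abelian variety with level $8$ structure.

\subsection*{Behavior at the boundary}
We claim that $\Omega^{g,r}_{m,m'}\in\Omega^{g+r}[\mathcal A_g^r]$. It suffices to check this near a general point of a boundary divisor $\{\varepsilon=0\}$ of a smooth compactification. There the abelian scheme extends to a semi-abelian scheme. Choose a symplectic basis whose $a$-cycles span a lattice containing the vanishing cycles. Then
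\[
 Z=B\,\frac{\log\varepsilon}{2\pi i}+Z_0
\]
with $Z_0$ holomorphic and $B$ positive semidefinite, integral and divisible by $8$ \cite[Ch.~III]{FaltingsChai}. A multiple of each of the $r$ tautological sections extends to the semi-abelian scheme and so lifts to its Lie algebra. Therefore $w_l$ is holomorphic up to a term $Zc+c'$, which we may discard.

By \eqref{eq:transformation} the form is still a series of shape \eqref{eq:Omega} in this basis. A term with $Bx=0$ is holomorphic. A term with $Bx\neq0$ is a positive integral power of $\varepsilon$ times a form with at most a simple pole, so it is holomorphic too. By the maximum principle the series converges across $\varepsilon=0$, which proves the claim.

\section{Two fibrations of a space of polynomials}\label{sec:fibrations}

For $n\geq2$, let $U_n$ be the space of monic polynomials $f(t)$ of degree $n$ with $f(0)\disc f\neq0$, and put
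\[
 X_n=\{(f,\delta)\in U_n\times\Gm\ :\ \delta^4=f(0)\disc f\}.
\]
The group $\mu_4$ acts on $\delta$. The aim of this section is to control the forms on $X_n$ that transform by a character $\chi$ of order $4$.

\subsection*{Motives of cyclic covers}
We work in Voevodsky's category of geometric motives over $\C$ with complex coefficients \cite{Voevodsky}. Let $\TT$ be the thick subcategory generated by the Tate twists of the motives of the $A^j$, $j\geq0$. It is closed under tensor products and duals, and it contains the motives of complements of hyperplane arrangements.

For a unit $\lambda$ on a variety $Y$, let $M(Y,\lambda)$ be the $\chi$-part of the motive with compact supports of the cover $\delta^4=\lambda$. It depends only on $\lambda$ modulo fourth powers. We use the localization triangles and the following rules:
\begin{itemize}
\item[-] $M(Y\times Y',\lambda\lambda')=M(Y,\lambda)\otimes M(Y',\lambda')$.
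\item[-] $M(Y/G,\lambda)=M(Y,\lambda)^G$ if a finite group $G$ acts freely and preserves $\lambda$.
\item[-] $M(\Gm,t^e)=0$ unless $4\mid e$. Indeed, $-1\in\mu_4$ then acts on each component of the cover by a translation, hence trivially on the motive.
\end{itemize}
In particular $M(\Gm,t^e)\in\TT$ for all $e$.

We also need the Fermat motive
\[
 Q_n=M(H_n,c_1\cdots c_n),\qquad H_n=\{c\in\Gm^n:\ c_1+\cdots+c_n=1\}.
\]
It lies in $\TT$ by the usual inductive structure \cite{ShiodaKatsura}. To see this, put $s=c_1+\cdots+c_{n-1}$. The locus $s\neq0$ contributes $Q_{n-1}\otimes M(\Gm\smallsetminus\{1\},s^{n-1}(1-s))$, and for $n\geq3$ the locus $s=0$ contributes $Q_{n-2}\otimes M(\Gm,t^{n-1})$. The curves $\delta^4=s^{n-1}(1-s)$ are birational to quotients of the Fermat quartic, whose Jacobian is isogenous to $A^3$.

The variety $H_n$ is the complement of $n$ hyperplanes in general position in $\mathbb A^{n-1}$. So the Betti realization of $Q_n$ is one-dimensional \cite{Hattori}, and the symmetric group $S_n$ acts on it by a character $\rho$, either trivial or the sign. By complex conjugation, $\rho$ is the same for $\chi$ and $\bar\chi$. The $\rho$-isotypic summand $Q_n^\rho$ has Euler characteristic $\pm1$. Consequently the unit object is a direct summand of $Q_n^\rho\otimes(Q_n^\rho)^\vee$.

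\subsection*{The two fibrations}
Fix $e\in\Z$. Let $R$ be the space of pairs $(f,h)$ of monic polynomials of degrees $n$ and $n-1$ with $f(0)\Res(f,h)\neq0$, and put $\lambda=f(0)^e\Res(f,h)$. We write $\Conf_k$ for the space of $k$ distinct ordered points of $\Gm$.

First we fiber $R$ over $h$. Reduction modulo $th$ identifies the fiber with the unit group of $\C[t]/(th)$. Stratify by the multiplicity $e_0\geq0$ of $0$ as a root of $h$ and by the multiplicities $e_1,\dots,e_k$ of its other roots $b_1,\dots,b_k$. Order these roots, and use the Taylor coefficients of $f$ at $0,b_1,\dots,b_k$ as coordinates. The stratum becomes the product of $\Conf_k\times\Gm^{k+1}$ with an affine space, and
\[
 \lambda=\pm f(0)^{e+e_0}\prod_jf(b_j)^{e_j}
\]
is a monomial on $\Gm^{k+1}$. Every stratum thus contributes an object of $\TT$, and so $M(R,\lambda)\in\TT$.

Next we fiber $R$ over $f$. Stratify by the multiplicities $e_1,\dots,e_k$ of the roots $a_1,\dots,a_k$ of $f$, order the roots, and write
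\[
 \frac{h}{f}=\sum_{j=1}^k\sum_{l=1}^{e_j}\frac{c_{jl}}{(t-a_j)^l}.
\]
The only conditions are $\sum_jc_{j1}=1$ and $c_{j,e_j}\neq0$, and $h(a_j)$ is $c_{j,e_j}$ times a unit on $\Conf_k$. If some $e_j$ is at least $2$, the linear condition eliminates the affine coordinate $c_{j1}$. The stratum is then the product of $\Conf_k\times\Gm^k$ with an affine space, where the coordinates on $\Gm^k$ are $a_j^eh(a_j)$. Again $\lambda$ is a monomial in these coordinates, so the contribution lies in $\TT$.

By localization, the remaining stratum, where $f$ is squarefree, also contributes an object of $\TT$. With ordered roots this stratum is $\Conf_n\times H_n$. Since $c_{j1}=h(a_j)/f'(a_j)$, we have $\lambda=\pm f(0)^e\disc f\cdot\prod_jc_{j1}$. Therefore
\[
 \bigl(M(\Conf_n,f(0)^e\disc f)\otimes Q_n\bigr)^{S_n}\in\TT .
\]
This object has $M(\Conf_n,f(0)^e\disc f)^\rho\otimes Q_n^\rho$ as a summand. Tensoring with $(Q_n^\rho)^\vee$ shows that $M(\Conf_n,f(0)^e\disc f)^\rho\in\TT$.

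The last motive is $M(U_n,f(0)^e(\disc f)^{\sigma})$, with $\sigma=1$ if $\rho$ is trivial and $\sigma=-1$ otherwise, because the sign character belongs to the cover $\sqrt{\disc f}$. Take $e=\sigma$ and let $\chi$ run over both characters of order $4$. We find that both corresponding parts of the motive with compact supports of $X_n$ lie in $\TT$.

\begin{theorem}\label{thm:polynomials}
Every form in $\Omega^p[X_n]$ on which $\mu_4$ acts by a character of order $4$ is of type $A$.
\end{theorem}

\begin{proof}
Write $\mathsf h(X)$ for the dual of the motive of $X$. For smooth $X$ it is a twist and shift of the motive with compact supports, so $\mathsf h(X_n)^\chi\in\TT$.

We use Bondarko's weight structure \cite{Bondarko}. Chow motives have weight $0$, the shift $[1]$ raises weights by one, and there are no nonzero morphisms from weights $\leq0$ to weights $\geq1$. Since $\TT$ is generated by Chow motives, the weight structure restricts to $\TT$. The objects of weight $0$ in $\TT$ are the summands of sums of motives $\mathsf h(A^j)(l)[2l]$.

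Let $\overline X_n$ be a compactification with normal crossing boundary. By the Gysin triangles, the cone of $\mathsf h(\overline X_n)\to\mathsf h(X_n)$ has weights $\geq1$. In particular $\mathsf h(X_n)^\chi$ has weights $\geq0$. So there is a triangle $L\to\mathsf h(X_n)^\chi\to L'$ in $\TT$ with $L$ of weight $0$ and $L'$ of weights $\geq1$. By the orthogonality just recalled, the maps $\mathsf h(\overline X_n)\to\mathsf h(X_n)^\chi$ and $L\to\mathsf h(X_n)$ lift to morphisms of Chow motives
\[
 \mu:\mathsf h(\overline X_n)\to L,\qquad\mu':L\to\mathsf h(\overline X_n).
\]
Let $\alpha$ be a form in the $\chi$-part of $\Omega^p[X_n]$. Then $\mu'\mu(\alpha)$ and $\alpha$ have the same restriction to $H^p(X_n,\C)$. Both have Hodge type $(p,0)$, since $\mu$ and $\mu'$ are algebraic correspondences. Hence they are equal, and (A2) applies.
\end{proof}

\section{From hyperelliptic curves to abelian surfaces}\label{sec:surfaces}

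Let $g\geq3$ be odd and put $r=g-2$. We consider the curves of genus $g$
\begin{equation}\label{eq:curves}
 y^2=t\,f_1(t)\,f_2(t),\qquad f_1\in U_{g-1},\quad f_2\in U_{g+1},\quad\Res(f_1,f_2)\neq0 .
\end{equation}

\subsection*{Thomae's formulas}
Let $I$ be a subset of the $2g+1$ finite branch points, $I^c$ its complement and $\Delta$ the Vandermonde determinant. Let $\Pi$ be the matrix of $a$-periods of the differentials $t^jdt/y$, $0\leq j<g$. To $I$ and the symplectic basis one attaches a characteristic $m(I)$, which is even for $|I|=g$ and odd for $|I|=g-1$. Thomae's two formulas (\cite{Thomae}, see also \cite[Section 2]{Bernatska}) state that, up to nonzero constants,
\begin{align*}
 \theta[m(I)](Z,0)&=(\det\Pi)^{1/2}\bigl(\Delta(I)\Delta(I^c)\bigr)^{1/4}&&\text{if }|I|=g,\\
 \sum_j\partial_{\xi_j}\theta[m(I)](Z,0)\,v_j&=(\det\Pi)^{1/2}\bigl(\Delta(I)\Delta(I^c)\bigr)^{1/4}\prod_{a\in I}(t-a)\,\frac{dt}{y}&&\text{if }|I|=g-1 .
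\end{align*}
Let $m$ be the odd characteristic attached to the roots of $f_1$, and $m'$ the even characteristic attached to the roots of $tf_1$. Multiplying the two formulas, we obtain
\begin{equation}\label{eq:Thomae}
 s_{m,m'}=\mathrm{const}\cdot\bigl(f_1(0)\disc f_1\cdot f_2(0)\disc f_2\bigr)^{1/4}\cdot\frac{f_1\,dt}{y}\otimes\bigwedge_{j=0}^{g-1}\frac{t^j\,dt}{y}.
\end{equation}

The monodromy of the family \eqref{eq:curves} preserves $m$ and $m'$. By \eqref{eq:transformation} it multiplies $s_{m,m'}$ and the pullback $\Omega$ of $\Omega^{g,0}_{m,m'}$ by the same character. By \eqref{eq:Thomae} this is the monodromy character of $\delta_1\delta_2$, where $(f_1,\delta_1)\in X_{g-1}$ and $(f_2,\delta_2)\in X_{g+1}$. So $\Omega$ is single-valued on the open subset $\Res(f_1,f_2)\neq0$ of $X_{g-1}\times X_{g+1}$, and each of the two groups $\mu_4$ acts on it by a character of order $4$.

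On the finite \'etale cover given by level $8$ structures, $\Omega$ extends to a compactification by Section \ref{sec:forms}. Taking the trace gives $\Omega\in\Omega^g[X_{g-1}\times X_{g+1}]$. By the K\"unneth formula, $\Omega$ is a sum of products of forms to which Theorem \ref{thm:polynomials} applies. Thus $\Omega$ is of type $A$.

\subsection*{Restriction to nodal curves}
The form $\Omega$ is regular on all of $X_{g-1}\times X_{g+1}$. We restrict it to the locus where $f_1$ and $f_2$ have $r$ common roots. Near a general point of this locus we have local coordinates $a_j,t_l,\varepsilon_l$ given by
\[
 f_1=(t-a_1)\prod_{l=1}^r(t-t_l-\varepsilon_l),\qquad
 f_2=(t-a_2)(t-a_3)(t-a_4)\prod_{l=1}^r(t-t_l+\varepsilon_l).
\]
At $\varepsilon=0$ the curve \eqref{eq:curves} is obtained from the genus two curve $C:y^2=t\prod_j(t-a_j)$ by identifying the two points $P_l,\iota P_l$ above each $t_l$. The smoothing parameters of the nodes are the $\varepsilon_l^2$. Take the vanishing cycles as the last $r$ of the $a$-cycles. By \cite[Ch.~III]{Fay},
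\[
 Z=\frac1{\pi i}\operatorname{diag}(0,0,\log\varepsilon_1,\dots,\log\varepsilon_r)+Z_0
\]
with $Z_0$ holomorphic. At $\varepsilon=0$, the upper left $2\times2$ block of $Z_0$ is the period matrix of $C$. The columns of its upper right block are the Abel-Jacobi images $w_l$ of the divisors $P_l-\iota P_l$.

The right-hand side of \eqref{eq:Thomae} has a nonzero limit at $\varepsilon=0$, since the $t^jdt/y$ remain a basis of sections of the dualizing sheaf. It follows that the last $r$ entries of $m_1$ and $m_1'$ are integers, for otherwise every term of $s_{m,m'}$ would tend to zero. We may take these entries to be $0$. The first two coordinates of $m$ and $m'$ then form an odd and an even characteristic $n,n'$ in genus two.

The term of $\Omega$ indexed by $x$ is $\prod_l\varepsilon_l^{|x_{l+2}|^2}$ times a form with at most logarithmic poles along the $\varepsilon_l=0$. If $x_{l+2}\neq0$, the exponent of $\varepsilon_l$ is a positive integer and the term restricts to zero on $\varepsilon_l=0$. For the remaining terms $x=(x',0)$ we have $(dZ\,x)_{l+2}=x'^{\,\mathsf T}dw_l$ on $\varepsilon=0$. Hence the restriction of $\Omega$ is the pullback of $\Omega^{2,r}_{n,n'}$ under
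\begin{equation}\label{eq:AJ}
 (C,P_1,\dots,P_r)\longmapsto(\operatorname{Jac}C,\ P_1-\iota P_1,\dots,P_r-\iota P_r).
\end{equation}

\begin{theorem}\label{thm:surfaces}
Let $r\geq1$ be odd, and let $n$ be an odd and $n'$ an even characteristic in genus two. Then the form $\Omega^{2,r}_{n,n'}$ on $\mathcal A_2^r$ is of type $A$.
\end{theorem}

\begin{proof}
Let $\mathcal C^r$ be the $r$-th fiber power of the universal curve of genus two with level $8$ structure. The data $(a_j,P_l,\delta_1,\delta_2)$, together with a level structure, are parametrized by a smooth variety. Take the component that contains the points considered above. It maps to $X_{g-1}\times X_{g+1}$ and dominates $\mathcal C^r$. On this component the pullbacks of $\Omega$ and $\Omega^{2,r}_{n,n'}$ agree locally, hence everywhere. By (A1), the pullback of $\Omega^{2,r}_{n,n'}$ to $\mathcal C^r$ under \eqref{eq:AJ} is of type $A$.

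The map $\mathcal C^{2r}\to\mathcal A_2^r$ with components $P_l-\iota P_l+P_l'-\iota P_l'$ is dominant. Since \eqref{eq:Omega} is linear in each $dw_l$, the pullback of $\Omega^{2,r}_{n,n'}$ under this map is a sum of $2^r$ pullbacks of the form on $\mathcal C^r$. By (A1), $\Omega^{2,r}_{n,n'}$ is of type $A$.

This proves the theorem for one pair $(n,n')$. The group $\mathrm{Sp}_4(\Z/2)\cong S_6$ acts transitively on such pairs, so \eqref{eq:transformation} gives it for all of them.
\end{proof}

\section{Algebraicity of the cycles}\label{sec:cycles}

Let $\VV_p$ be the space of cusp forms $F$ of weight $p+1$, for arbitrary congruence subgroups, such that $\omega_F$ is of type $A$. By (A1) this condition does not depend on the level. The space $\VV_p$ is stable under $\mathrm{GL}_2^+(\Q)$, since this group acts through isogenies.

The following reduction will be used twice: \emph{if $\VV_p$ contains all newforms of weight $p+1$ with complex multiplication by $K$, then it contains all $\theta^{(p)}_{u,N}$.} To see this, divide $x$ by a greatest common divisor $d$ of $u$ and $N$, and expand the congruence condition in characters of $(\OO/(N/d))^\times$. This writes $\theta^{(p)}_{u,N}$ as a finite linear combination of series $F(k\tau)$, with $F$ such a newform and $k\geq1$.

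\begin{theorem}\label{thm:main}
The Hodge classes predicted by complex multiplication by $\Q(i)$ are algebraic. More precisely, let $p\geq1$ and let $F$ be any of the series $\theta^{(p)}_{u,N}$, or any newform of weight $p+1$ with complex multiplication by $K$. Then $\omega_F\times\bar\nu^{\times p}$ is a linear combination of classes of algebraic cycles on $W\times A^p$.
\end{theorem}

\begin{proof}
For $p=1$, Shimura's theorem \cite{Shimura} says that the abelian variety attached to a newform with complex multiplication by $K$ is isogenous over $\C$ to a power of $A$. By (A2) and the reduction above, the theorem holds for $p=1$.

Now suppose that $p+p'\geq3$ is odd and that the theorem holds for $p'$. We show that it holds for $p$. This suffices: $p'=1$ gives all even $p$, and then $p'=2$ gives all odd $p$.

Apply Theorem \ref{thm:surfaces} with $r=p+p'-2$ and
\[
 n_1=n_2=n_2'=(0,\tfrac12),\qquad n_1'=(0,0).
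\]
The summation variable is $(x,y/2)$, with $x\in\OO$ and $y\equiv\pm1\bmod(2+2i)$, and $\varphi$ equals $\pm i$ with the same sign. Since $p+p'$ is odd, the two signs contribute equally.

Let $N$ be a positive multiple of $4$. We pull back by
\[
 Z=\begin{pmatrix}\tau&2/N\\2/N&\tau'\end{pmatrix},\qquad
 w_l=\begin{cases}(Nz_l,0)&\text{for }l\leq p-1,\\(0,Nz_l')&\text{for }l\geq p.\end{cases}
\]
This is the diagonal embedding followed by a rational symplectic translation and an isogeny. For a sufficiently small congruence subgroup it therefore defines a morphism from a product of two open Kuga-Sato varieties, of dimensions $p$ and $p'$, to $\mathcal A_2^r$. Up to a nonzero constant, the pullback of $\Omega^{2,r}_{n,n'}$ is the top-degree form with coefficient
\begin{equation}\label{eq:restriction}
 \sum_{y\equiv1\ (2+2i)}G_y(\tau)\,y^{p'}e^{\pi i|y|^2\tau'/4},\qquad
 G_y(\tau)=\sum_{x\in\OO}x^p\,e^{2\pi i\operatorname{Re}(x\bar y)/N}e^{\pi i|x|^2\tau}.
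\end{equation}
The cusp form $G_y$ depends only on $y$ modulo $N$. So \eqref{eq:restriction} is the finite sum $\sum_uG_u(\tau)\,\theta^{(p')}_{u,N}(\tau'/8)$, whose second factors lie in $\VV_{p'}$ by assumption. Rewrite the sum in terms of a basis of the span of these factors and apply (A3). It follows that every Fourier coefficient of \eqref{eq:restriction} with respect to $\tau'$ lies in $\VV_p$.

Let $u\equiv1\bmod(2+2i)$ be prime to $N$. There are infinitely many Gaussian primes $\varpi\equiv u\bmod N$ whose norm is a rational prime. For each of them, the only $y\equiv1\bmod(2+2i)$ with $|y|=|\varpi|$ are $\varpi$ and $\bar\varpi$. Hence
\[
 \varpi^{p'}G_u+\bar\varpi^{p'}G_{\bar u}\in\VV_p .
\]
By unique factorization, two such primes of different norms give different values of $(\varpi/\bar\varpi)^{p'}$. So $G_u\in\VV_p$.

By Poisson summation, $\tau^{-p-1}G_u(-1/\tau)$ is a nonzero multiple of $\theta^{(p)}_{u,N}(\tau/2N^2)$. Every element of $\OO$ prime to $N$ is congruent to a unit modulo $2+2i$. We conclude that $\theta^{(p)}_{u,N}\in\VV_p$ for all $u$ prime to $N$.

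Finally, let $F=\sum a_kq^k$ be a newform of weight $p+1$ with complex multiplication by $K$. Choose $N$ divisible by $4$ and by the conductor of its Hecke character. Then
\[
 F^{(N)}=\sum_{(k,N)=1}a_kq^k
\]
is a linear combination of the $\theta^{(p)}_{u,N}$ with $u$ prime to $N$, so it lies in $\VV_p$. It is a nonzero vector in the irreducible automorphic representation generated by $F$, and it is fixed by a compact open subgroup with determinant $\widehat\Z^\times$. By irreducibility and strong approximation, $F$ is a linear combination of $\mathrm{GL}_2^+(\Q)$-translates of $F^{(N)}$. Hence $F\in\VV_p$, and the reduction above completes the proof.
\end{proof}

We now pass to Grothendieck motives, whose morphisms are algebraic correspondences with rational coefficients modulo homological equivalence. Let $M(F)$ be Scholl's motive of a newform $F$ \cite{Scholl}. A Hecke character $\psi$ of $K$ of infinity type $(p,0)$ is a finite-order twist of the $p$-th power of the character of $A$. Its motive $M(\psi)$ is cut out of $\mathsf h^p(A^p)$ tensored with an Artin motive over $K$. We take coefficients in a number field containing the values of $\psi$.

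\begin{theorem}\label{thm:motives}
Let $F$ be the newform of weight $p+1\geq2$ attached to a Hecke character $\psi$ of $\Q(i)$.
\begin{itemize}
\item[(i)] Over $\overline\Q$, the motive $M(F)$ is a direct summand of a sum of copies of $\mathsf h^p(A^p)$. The Hodge conjecture, and the Tate conjecture over every number field, hold for all tensor products of such motives and of $\mathsf h(A)$.
\item[(ii)] Over $\Q$, the motive $M(F)$ is isomorphic to the restriction of scalars of $M(\psi)$.
\item[(iii)] If $p$ is even, then at every prime of good reduction that is inert in $\Q(i)$, the geometric $\ell$-adic cohomology of the reduction of $M(F)$ is spanned by algebraic cycles.
\end{itemize}
Moreover, for every newform $F'$ of weight at least $2$, with or without complex multiplication, the Tate conjecture holds for $M(F')\otimes\mathsf h(A^k)$, for all $k$ and over every number field.
\end{theorem}

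\begin{proof}
The Betti realization of $M(F)$ has Hodge types $(p,0)$ and $(0,p)$. On each component of $W$, its $(p,0)$-part is spanned by forms attached to translates of Galois conjugates of $F$. All of these lie in $\VV_p$ by Theorem \ref{thm:main}. The cycles provided by that theorem can be specialized to $\overline\Q$. They give a morphism $\mu:\mathsf h^p(A^p)^{\oplus k}\to M(F)$ whose image contains the $(p,0)$-part. Being rational, $\mu$ is surjective on cohomology.

Let $\mu^*$ be the transposed correspondence, restricted to $M(F)$. The Hodge-Riemann forms are definite on $H^{p,0}(W)$ and on $H^{p,0}(A^p)$, so $\mu\mu^*$ is invertible on the cohomology of $M(F)$. By the Cayley-Hamilton theorem its inverse is a polynomial in $\mu\mu^*$. Thus $\mu$ splits. The Hodge and Tate conjectures hold for powers of $A$ \cite{Tate}, and averaging over a Galois group gives cycles over the required number field. This proves (i).

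The two motives in (ii) have isomorphic $\ell$-adic realizations, compatibly with the coefficients. By (i), the morphisms between them in either direction span the corresponding spaces of Galois-equivariant maps. Invertibility is a Zariski open condition, so there are morphisms in both directions that are invertible on cohomology. By Cayley-Hamilton they are isomorphisms.

For (iii), specialize the splitting in (i). At an inert prime $A$ is supersingular, so the even cohomology of its powers is spanned by products of divisors.

For the last statement, suppose that $F'$ does not have complex multiplication by $K$. If it has no complex multiplication, its Galois representations remain absolutely irreducible on every open subgroup \cite{Ribet}. If it has complex multiplication by another field, the infinity types of its characters differ from those occurring in the cohomology of $A^k$ and its Tate twists. In both cases there are no nonzero Tate classes. The remaining case is covered by (i).
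\end{proof}

\section{Outlook}

The argument leaves several questions open.

\subsection*{Other imaginary quadratic fields}
The field $\Q(i)$ enters through \eqref{eq:product}. Its norm form is a sum of two squares, so its theta series are products of two Riemann theta functions, whose monodromy Thomae's formulas describe. For $\Q(\sqrt{-3})$ one may hope to use cyclic trigonal curves and the cubic version of Section \ref{sec:fibrations}, but we have not carried this out. For the other fields, including those studied numerically in \cite{BDP}, we do not know a substitute for \eqref{eq:Thomae}.

\subsection*{Explicit cycles}
In the first fibration of Section \ref{sec:fibrations}, only polynomials $h$ that are a power of $t$ times a fourth power contribute. In the coordinates of the second fibration, these sweep out families of linear subspaces in Fermat quartics. It would be interesting to follow these families through Sections \ref{sec:surfaces} and \ref{sec:cycles} and obtain equations for the cycles.

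\subsection*{Rational equivalence}
Theorem \ref{thm:motives} is a statement modulo homological equivalence. We have not shown that the correspondences induce isomorphisms of Chow groups, as the Bloch-Beilinson conjectures predict.

\end{document}
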